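\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\begin{document}

\title{P\'olya's conjecture for Dirichlet eigenvalues of simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove P\'olya's conjecture for all Dirichlet eigenvalues of every simplex in every dimension, with a negative correction of the order of the second Weyl term. This includes the regular tetrahedron, which does not tile space. For a tetrahedron of volume $V$ and surface area $S$ we also show that $\sqrt{\lambda_n}-(6\pi^2n/V)^{1/3}$ lies between $S/(33V)$ and $3S/(2V)$ for every $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\lambda_1<\lambda_2\le\dots$ be the eigenvalues of the Dirichlet Laplacian on a domain, and let $N(k)=\#\{n:\lambda_n\le k^2\}$. Our main result is the following.

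\begin{thm}\label{main}
Let $T\subset\R^d$, $d\ge3$, be a simplex of volume $V$ and surface area $S$. Then for all $k>0$
\begin{equation}\label{eq:main}
N(k)\le \frac{Vk^d}{(4\pi)^{d/2}\,\Gamma(1+d/2)}
\left(1-\frac1{200}\min\Big\{1,\frac{\sqrt d\,S}{Vk}\Big\}\right).
\end{equation}
In particular, $T$ satisfies P\'olya's conjecture:
\begin{equation}\label{polya}
\lambda_n\ge4\pi\left(\frac{\Gamma(1+d/2)\,n}{V}\right)^{2/d},\qquad n=1,2,\dots
\end{equation}
\end{thm}

The ratio of the second Weyl term to the first is comparable to $-\sqrt d\,S/(Vk)$. Hence the correction has the right order in $k$, in the shape and in the dimension. In dimension three we bound every eigenvalue from both sides.

\begin{thm}\label{tetra}
For every tetrahedron and every $n\ge1$
\begin{equation}
\frac{S}{33V}\le\sqrt{\lambda_n}-\left(\frac{6\pi^2n}{V}\right)^{1/3}\le\frac{3S}{2V}.
\end{equation}
\end{thm}

Our starting point is the paper of Siudeja \cite{S}. It shows that for a triangle of area $A$ and perimeter $L$ the number $\sqrt{\lambda_1}$ lies between $\pi L/(4A)$ and $\pi L/(3A)$, the lower bound being due to Makai. It also conjectures finer bounds which combine an area term with a perimeter term. The lower one was recently proved in \cite{ELM}. Theorem \ref{tetra} is a bound of this type for the whole spectrum.

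P\'olya conjectured in 1954 that (\ref{polya}) holds for all domains, and he proved it in \cite{Po} for domains which tile the space. Every triangle tiles the plane, so simplices of dimension two are covered. In dimension three the argument fails already for the regular tetrahedron. For arbitrary domains (\ref{polya}) is known with an extra factor $d/(d+2)$, see \cite{B,LY}, and the underlying bounds for Riesz means have been improved for convex domains in \cite{FL}. The conjecture itself has been proved for balls \cite{FLPS}, annuli and spherical shells \cite{FLPS2,Li}, certain products \cite{L,HW}, and certain domains with pieces removed \cite{JL}. Very recently Tang and Wang \cite{TW} proved it for bounded simply connected planar domains, by a method specific to the plane. We are not aware of an earlier proof for any simplex which does not tile. By \cite[Theorem 2.8]{L}, Theorem \ref{main} also gives (\ref{polya}) for the product of a simplex with any open set of finite measure.

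The constants in the correction terms are not optimal. The two-term Weyl formula predicts the limit $\pi S/(8V)$ for the difference in Theorem \ref{tetra}. We do not treat the Neumann part of the conjecture.

The proof has two parts. Both use the fact that the translations which place a given loop inside $T$ form a smaller copy of $T$. This expresses the heat trace through a single random variable, as we explain in Section 2. For small $k$ the resulting bound on the heat trace is enough, and this is the content of Section 4.

For large $k$ we show in Section 3 that $N$ is a polynomial plus a function with no Fourier spectrum in $(-4r,4r)$, where $r$ is the inradius. This gap is wide enough to keep the oscillations of $N$ below the second Weyl term. The estimates are in Sections 5 and 6. They can be made uniform in $d$ because the polynomial is an average of polynomials with real roots.

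Brownian loops have been used for heat traces since Kac \cite{K}, and their convex hulls appear in the work of Goldman \cite{Go}. Terminating spectral expansions for polyhedra and polygons go back to \cite{Fe,BS}. The Tauberian inequality we use is due to Safarov \cite{Sa}. All decimal numbers below come from evaluating explicit expressions and can be checked on a calculator.

\section{The heat trace and notation}

Both theorems are invariant under scaling and translation. We may therefore assume that
$$T=\{x:\nu_i\cdot x<1,\ i=0,\dots,d\},$$
where the $\nu_i$ are the outer unit normals. Then $r=1$ and $S=dV$. Let $w_i$ be the area of the $i$-th facet divided by $S$, so that $\sum w_i=1$ and $\sum w_i\nu_i=0$. Put
$$C=\frac{V}{(4\pi)^{d/2}\Gamma(1+d/2)},\qquad
g_j=\frac{\Gamma(1+d/2)}{\Gamma(1+(d-j)/2)},\qquad g=g_1 .$$
Note that $g_2=d/2$. We will use Watson's inequality \cite{W2}
\begin{equation}\label{watson}
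\Gamma(x+\tfrac12)^2>(x-\tfrac14)\,\Gamma(x)^2,\qquad x\ge\tfrac12 .
\end{equation}
Taking $x=(d+1)/2$ and $x=d/2$ gives
\begin{equation}\label{g}
\frac{2d+1}4<g^2<\frac{d^2}{2d-1},\qquad\text{hence}\quad g<\sqrt{\frac d2}\Big(1+\frac1{3d}\Big).
\end{equation}

Let $\beta$ be a standard Brownian bridge in $\R^d$ on $[0,1]$, and define
$$h_i=\sqrt2\max_{[0,1]}\nu_i\cdot\beta,\qquad M=\sum_i w_ih_i,\qquad m_j=\E M^j .$$

\begin{lem}\label{heat}
For all $t>0$
$$Z(t):=\sum_n e^{-t\lambda_n}=\frac{V}{(4\pi t)^{d/2}}\,\E\big(1-\sqrt t\,M\big)_+^d .$$
\end{lem}

\begin{proof}
The diagonal of the heat kernel at $x$ is $(4\pi t)^{-d/2}$ times the probability that $x+\sqrt{2t}\,\beta$ stays in $T$. For a fixed path the admissible $x$ form the set $\{x:\nu_i\cdot x<1-\sqrt t\,h_i \text{ for all } i\}$. The vectors $(\nu_i\cdot y)_i$, $y\in\R^d$, fill the hyperplane $\sum w_iz_i=0$, so some $y$ satisfies $\nu_i\cdot y=h_i-M$ for all $i$. Our set is thus a translate of $\{x:\nu_i\cdot x<1-\sqrt t\,M \text{ for all } i\}$, which has volume $V(1-\sqrt t\,M)_+^d$. Now apply Fubini's theorem.
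\end{proof}

The law of $M$ depends on $T$, but the next estimates do not.

\begin{lem}\label{M}
We have $m_1=\sqrt\pi/2$, $m_2\le5/6$ and $m_1^j\le m_j\le\Gamma(1+j/2)$. Moreover
\begin{align}
\E(1-bM)_+^d&\le(1-0.828\,b)^d &&\text{if } 0\le b\,(d+2.3)\le2.74,\label{power}\\
\Prob(M>m_1+x)&\le e^{-4x^2} &&\text{if } x\ge0.\label{tail}
\end{align}
\end{lem}

\begin{proof}
Since $\Prob(h_i>x)=e^{-x^2}$, we have $\E h_i^j=\Gamma(1+j/2)$. This gives $m_1$, and by Jensen's inequality the bounds for $m_j$.

Because $\sum w_i\nu_i=0$, we can also write $M=\sum w_iG_i$ with $G_i=h_i-\sqrt2\int_0^1\nu_i\cdot\beta$. All the $G_i$ have the law of one variable $G$, so $\E\varphi(M)\le\E\varphi(G)$ for convex $\varphi$. This law was found by Darling \cite{D}; see \cite[(18), (80) and Table 1]{J}. It satisfies $\E G^2=5/6$ and
$$\E e^{-sG}=2\sqrt\pi\,s\sum_{j\ge1}\exp(-\zeta_js^{2/3}),$$
where the $-\zeta_j$ are the zeros of the Airy function, $\zeta_1=2.33810\ldots$, $\zeta_2=4.08794\ldots$, $\zeta_3=5.52055\ldots$. For $s=1.4^3=2.744$ the right side is $0.1029\ldots$, while $e^{-0.828s}=0.1031\ldots$. By convexity in $s$,
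$$\E e^{-s(M-0.828)}\le1\qquad\text{for } 0\le s\le2.744.$$
Take $s=db/(1-0.828b)$, which lies in this range. Then
$(1-bM)_+^d\le(1-0.828b)^de^{-s(M-0.828)}$, and (\ref{power}) follows.

A closed curve $\eta$ of length $\ell$ lies in a ball of radius $\ell/4$, centered at the midpoint of two points which bisect its length. As $\sum w_i\nu_i=0$, we get
$$\sum w_i\max(\pm\nu_i\cdot\eta)\le\ell/4\le\|\eta'\|_{L^2}/4.$$
Hence replacing $\beta$ by $\beta+\eta$ changes $M$ by at most $\frac{\sqrt2}4\|\eta'\|_{L^2}$. A functional which is $\Lambda$-Lipschitz along the Cameron--Martin space exceeds its mean by $x$ with probability at most $e^{-x^2/(2\Lambda^2)}$, see \cite{Le}. This is (\ref{tail}).
\end{proof}

\section{The Weyl polynomial}

Put $y_j=g_jm_j$ and
$$P_n(k)=\sum_{j=0}^n(-1)^j\binom nj y_jk^{n-j}\quad(0\le n\le d),\qquad P=P_d .$$
Let $\tilde N$ and $\tilde P$ be the odd functions which agree with $N$ and $P$ on $(0,\infty)$. Both are $O(1+|k|^d)$.

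\begin{lem}\label{gap}
Suppose that $\int|\varphi(s)|(1+|s|)^d\,ds<\infty$ and that $\hat\varphi(\tau)=\int\varphi(s)e^{-is\tau}ds$ vanishes outside $[-4,4]$. Then for every $k$
$$\int\tilde N(k+s)\varphi(s)\,ds=C\int\tilde P(k+s)\varphi(s)\,ds .$$
\end{lem}

\begin{proof}
Let $R=\tilde N-C\tilde P$. Integrating term by term,
$$C\int_0^\infty P(k)\,2tk\,e^{-tk^2}dk=\frac{V}{(4\pi t)^{d/2}}\,\E(1-\sqrt t\,M)^d .$$
The same integral with $N$ in place of $CP$ is $Z(t)$. By Lemma \ref{heat} the two differ by at most $V\,\E[M^d;M>t^{-1/2}]$. So (\ref{tail}) gives $\langle R',e^{-tk^2}\rangle=O(e^{-a/t})$ as $t\to0$, for every $a<4$.

The Fourier transform $u$ of $R'$ is an even tempered distribution, and
$$F(p):=\langle u,e^{-p\tau^2}\rangle=\sqrt{\pi/p}\,\langle R',e^{-k^2/(4p)}\rangle=O(e^{-4ap}),\qquad p\to+\infty .$$
The function $F$ is the Laplace transform of the tempered distribution $u_*:\psi\mapsto\langle u,\psi(\tau^2)\rangle$, which is supported in $[0,\infty)$. Thus $F$ is holomorphic and polynomially bounded for $\operatorname{Re}p\ge1$. The Phragm\'en--Lindel\"of principle in the two quadrants of this half-plane shows that $e^{4ap}F(p)$ is polynomially bounded there as well. By the Paley--Wiener theorem $u_*$ is supported in $[16,\infty)$. Every even test function is a smooth function of $\tau^2$, so $u=0$ on $(-4,4)$. On this interval $\hat R$ is then a multiple of $\delta_0$, and being odd it vanishes.

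This proves the lemma for Schwartz functions with spectrum in $(-4,4)$. A general $\varphi$ is a limit of such functions in $L^1((1+|s|)^dds)$. Indeed, we can take $\varphi((1-\delta)s)\chi(\delta s)$ with $\delta\to0$, where $\hat\chi\in C_c^\infty(-1,1)$ and $\chi(0)=1$.
\end{proof}

Now we choose the test function. Let $\alpha=1+d/2$, and let $Y$ be a random variable with even density $\rho(s)$ proportional to $J_\alpha(2|s|)^2|s|^{-2\alpha}$. Then $\hat\rho$ is supported in $[-4,4]$ and $\rho(s)=O(|s|^{-d-3})$. By the Weber--Schafheitlin integral \cite[\S13.41]{W1}, for $0\le n\le d+1$ the moment $\E|2Y|^n$ is a constant multiple of
$$\frac{\Gamma(\alpha-\frac n2)\,\Gamma(\frac{n+1}2)}{\Gamma(\alpha+\frac{1-n}2)\,\Gamma(2\alpha+\frac{1-n}2)} .$$
Therefore, for $0\le n\le d-1$,
\begin{equation}\label{rec}
\E|Y|^{n+2}=(n+1)v_n\,\E|Y|^n,\qquad v_n=\frac{(d+1-n)(2d+3-n)}{16(d-n)} .
\end{equation}
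We write
$$\sigma^2=v_0=\frac{(d+1)(2d+3)}{16d},\qquad \sigma_+^2=v_{d-1}=\frac{d+4}8,\qquad \kappa_0=\sqrt{\frac\pi2},\qquad c=\frac{\kappa_0}\sigma .$$
The sequence $v_n$ is convex and $v_{d-2}\le v_0$ for $d\ge3$. Hence $v_n\le\sigma^2\le\sigma_+^2$ for $n\le d-2$. By (\ref{watson}),
$$\E|Y|=\frac{\Gamma(\alpha-\frac12)\Gamma(\alpha+\frac12)\Gamma(2\alpha+\frac12)}{2\sqrt\pi\,\Gamma(\alpha)^2\,\Gamma(2\alpha)}
>\frac{2d+3}{2d+2}\sqrt{\frac{4d+7}{16\pi}}\ge\frac1c .$$
The last step is equivalent to $2d^2-3d-8\ge0$, which holds for $d\ge3$.

The next inequality is a form of Safarov's Tauberian theorem \cite{Sa}. For $k>0$,
\begin{equation}\label{taub}
\E[\tilde N(k+Y)(1-cY)]\le N(k)\le\E[\tilde N(k+Y)(1+cY)] .
\end{equation}
To see the upper bound, note that by Fubini's theorem the right side minus $N(k)$ equals
$$\int_{x>0}\E[cY+1;Y>x]\,d\tilde N(k+x)+\int_{x\le0}\E[cY-1;Y>|x|]\,d\tilde N(k+x).$$
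The measure $d\tilde N$ is positive. Both integrands are nonnegative, because $\E[Y\mid Y>|x|]\ge\E|Y|\ge1/c$. The lower bound is symmetric.

Lemma \ref{gap} allows us to replace $\tilde N$ by $C\tilde P$ in (\ref{taub}). To evaluate the result, put
$$x_i=\E[Y^i(1+cY)]>0\quad(0\le i\le d),\qquad D=c\,\E|Y|^{d+1}.$$

\begin{lem}\label{poly}
If $d$ is odd and $k\ge\sigma$, then
\begin{equation}\label{two}
\sum_{i=0}^d(-1)^i\binom di x_iP_{d-i}(k)\le\frac{N(k)}C\le\sum_{i=0}^d\binom di x_iP_{d-i}(k).
\end{equation}
If $d$ is even and $k\ge d$, the upper bound holds with $D$ added to the right side.
\end{lem}

\begin{proof}
By Taylor's formula the two sums are $\E[P(k+Y)(1\mp cY)]$. It remains to compare $\tilde P(k+Y)$ with $P(k+Y)$ when $Y<-k$. There $1-cY>0$ and $-c|Y|<1+cY<0$.

For odd $d$ and $u<0$ we have $\tilde P(u)-P(u)=2\sum_{j\text{ odd}}\binom djy_ju^{d-j}\ge0$. This gives (\ref{two}).

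Let $d$ be even. The ratios $\Gamma(1+\frac i2)/\Gamma(\frac{1+i}2)$ increase with $i$, so $g_j$ and $\Gamma(1+j/2)$ are both at most $g^j$. Thus $y_j\le g^{2j}\le d^j\le k^j$. Consequently $|P(k+Y)|$ and $|\tilde P(k+Y)|$ are at most $|Y|^d$ when $Y<-k$. The error is at most $2c\,\E[|Y|^{d+1};Y<0]=D$.
\end{proof}

Let $\xi_i=(i-1)!!$ for even $i$, with $\xi_0=1$, and $\xi_i=\kappa_0\,i!!$ for odd $i$. From (\ref{rec}) and $\E|Y|\le\sigma$ we get
\begin{equation}\label{mom}
x_i\le\xi_i\sigma^i,\qquad D\le\kappa_0\,d!!\,\sigma_+^d .
\end{equation}
The only exception to the first bound is $i=d$ with $d$ odd, and then $x_d=D$.

Finally, set
$$k_*=d\quad\text{for }3\le d\le8,\qquad k_*=\frac{d+2}{2.5}\sqrt{\frac d2}\quad\text{for }d\ge9 .$$
Note that $k_*\ge d$. In our normalization (\ref{eq:main}) reads
\begin{equation}\label{goal}
\frac{N(k)}{Ck^d}\le1-\frac1{200}\min\Big\{1,\frac{d^{3/2}}k\Big\}.
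\end{equation}
We prove it in three cases, numbered by their sections:
\begin{enumerate}
\item[4)] $k\le k_*$,
\item[5)] $k\ge k_*$ and $d=3,4$,
\item[6)] $k\ge k_*$ and $d\ge5$.
\end{enumerate}

\section{Case: $k\le k_*$}

Take $t=d/(2k^2)$. Since $N(k)\le e^{tk^2}Z(t)$, Lemma \ref{heat} and (\ref{power}) give
\begin{equation}\label{low}
\frac{N(k)}{Ck^d}\le\Gamma\Big(1+\frac d2\Big)\Big(\frac{2e}d\Big)^{d/2}(1-0.828b)^d
\end{equation}
whenever $0\le b\le\sqrt t$ and $b(d+2.3)\le2.74$. For $d=3,\dots,8$ we can take $b=(2d)^{-1/2}$. The right side is then smaller than
$$0.95,\quad0.93,\quad0.90,\quad0.87,\quad0.84,\quad0.81,$$
respectively, and (\ref{goal}) holds.

For $d\ge9$ put $p=2+d/2$ and $R_2(z)=\sum(z-\lambda_n)_+^2$. By \cite[Theorem 2.1]{HH}, the function $R_2(z)/z^p$ is nondecreasing. Let $z_0=(1+4/d)k^2=p/t$. Then
$$R_2(z_0)\ge N(k)(z_0-k^2)^2=4N(k)/t^2,$$
and so
$$Z(t)=\frac{t^3}2\int_0^\infty e^{-tz}R_2(z)\,dz\ge\frac{2N(k)}{p^p}\int_p^\infty y^pe^{-y}dy\ge\frac{\Gamma(p+1)}{p^p}N(k).$$
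The last step holds because $(p+y)^pe^{-y}\ge(p-y)^pe^{y}$ for $0\le y\le p$. We use Lemma \ref{heat} and (\ref{power}) with $b=2.5/(d+2)\le\sqrt t$ to obtain
\begin{align*}
\frac{N(k)}{Ck^d}&\le\frac{d+4}{d+2}\Big(1+\frac4d\Big)^{d/2}\Big(1-\frac{2.07}{d+2}\Big)^d\\
&=\Big(1+\frac2{d+2}\Big)\Big(1-\frac4{(d+2)^2}\Big)^{d/2}\Big(1-\frac{0.07}d\Big)^d\\
&\le\exp\Big(\frac4{(d+2)^2}-0.07\Big)<0.97 .
\end{align*}
Again (\ref{goal}) holds.

\section{Case: $k\ge k_*$ and $d=3,4$}

Here we expand the upper bound in (\ref{two}) as
$$\sum_{n=0}^d\binom dn k^{d-n}\sum_{j=0}^n(-1)^j\binom nj x_{n-j}\,y_j .$$

For $d=3$, formula (\ref{rec}) and Lemma \ref{M} give
$$x_1=\sqrt{\tfrac{3\pi}8},\quad x_2=\tfrac34,\quad x_3=\tfrac{21}8x_1,\qquad
y_1=\tfrac{3\pi}8,\quad \tfrac{3\pi}8\le y_2\le\tfrac54,\quad0\le y_3\le\tfrac{9\pi}{16}.$$
Hence, already for $k\ge2.6$,
\begin{equation}\label{three}
N(k)/C\le k^3-0.278k^2-1.67k+4.27\le k^3-0.278k^2 .
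\end{equation}

For $d=4$ we have
\begin{gather*}
x_1=\sqrt{\tfrac{55\pi}{128}},\quad x_2=\tfrac{55}{64},\quad x_3=\tfrac{81}{32}x_1,\quad x_4=\tfrac{81}{32}x_2,\quad D\le8\kappa_0,\\
y_1=\tfrac43,\quad y_2\le\tfrac53,\quad y_3\ge\tfrac\pi2,\quad y_4\le4 .
\end{gather*}
Hence, for $k\ge4$,
$$N(k)/C\le k^4-0.685k^3-3.43k^2+14.97k+1.9\le k^4-0.57k^3 .$$
Both estimates are stronger than (\ref{goal}).

\begin{proof}[Proof of Theorem \ref{tetra}]
Here $C=V/(6\pi^2)$ and $S/V=3$. It is enough to show that
$$(k-\tfrac92)_+^3\le N(k)/C\le(k-\tfrac1{11})_+^3 .$$
For $k\ge2.6$ the upper bound follows from (\ref{three}). For $1\le k\le2.6$ we use (\ref{low}) with $b=0.47$ and get $N(k)/C\le0.74k^3\le(10k/11)^3$. For $k<1$ we have $N(k)=0$, because $\lambda_1\ge\pi^2/(4r^2)$ for convex domains \cite{Pr}.

For $k\ge9/2$ the left side of (\ref{two}) increases with $y_2$ and decreases with $y_3$. It is therefore at least $k^3-6.8k^2+13.4k-11.2$. This monic cubic and its first two derivatives are positive at $9/2$, so it exceeds $(k-9/2)^3$.
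\end{proof}

\section{Case: $k\ge k_*$ and $d\ge5$}

Let $b=g/k$, $b_*=g/k_*$ and $K=k-0.8g$. We have
\begin{equation}\label{bstar}
b_*(d+2.3)\le2.67,\qquad db_*\le2.5 .
\end{equation}
For $d\ge9$ this follows from (\ref{g}), which also gives $db_*\ge2.04$. For $d=5,6,7,8$ it follows from the values
$$db_*=g=1.661\ldots,\quad 1.805\ldots,\quad 1.938\ldots,\quad 2.063\ldots.$$
We first estimate the polynomials $P_n$, and then the sum in Lemma \ref{poly}.

\begin{lem}\label{roots}
$P_n(k)\le K^n$ for $0\le n\le d$.
\end{lem}

\begin{proof}
The entire function $1/\Gamma(1+z/2)$ is real, has genus one, and has only negative zeros. By Laguerre's theorem \cite[\S8.6]{T}, multiplying the $n$-th coefficient of $(1+z)^d$ by the value of such a function at $n$ keeps all the roots real and negative. Therefore
$$\sum_{j=0}^d(-1)^j\binom dj g_ju^{d-j}=\prod_{i=1}^d(u-\theta_i),\qquad\theta_1\ge\dots\ge\theta_d>0 .$$
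It follows that $P(k)=\E\prod(k-\theta_iM)$. Differentiating,
$$\binom dnP_n(k)=\E\,e_n(k-\theta_1M,\dots,k-\theta_dM),$$
where $e_n$ is the elementary symmetric polynomial.

The mean of the $\theta_i$ is $g$. By (\ref{g}), their mean square is
$$dg^2-\tfrac12d(d-1)<\eta g^2,\qquad\text{where }\ \eta=\frac{3d-1}{2d}.$$
If two of them are at least $g+\delta$, with $\delta>0$, their variance is at least $2\delta^2/(d-2)$. Hence
\begin{equation}\label{second}
\theta_2\le g\left(1+\sqrt{\frac{(d-1)(d-2)}{4d}}\right)\le\frac{k_*}{1.69}.
\end{equation}
Indeed, for $d=5,\dots,8$ the middle expression is below $2.95$, $3.46$, $3.95$, $4.43$. For $d\ge9$ we use (\ref{bstar}) and $2.67(1+\sqrt d/2)/(d+2.3)<1/1.69$.

For any $d$ real numbers, Maclaurin's inequality for their absolute values bounds $e_n/\binom dn$ by the $n$-th power of their root mean square. If at most one of them is negative, then $e_n/\binom dn\le(e_1/d)_+^n$. To see this, let $-s$ be the negative number and write $e_j=e_j'-se_{j-1}'$, where $e_j'$ refers to the other numbers. We may assume $e_n>0$. The ratios $e_j'/e_{j-1}'$ decrease, so $e_1,\dots,e_n$ are all positive. Newton's inequalities, which hold for all real numbers, then give the claim.

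Put $\omega=k/k_*\ge1$ and $F(x)=(1-2b_*x+\eta b_*^2x^2)^{d/2}$. Define $W\ge0$ by
$$W^d=(1-bM)_+^d\ \text{ if } M\le1.69\,\omega,\qquad W^d=F(M/\omega)\ \text{ otherwise}.$$
By (\ref{second}) and the last paragraph, $P_n(k)\le k^n\E W^n\le k^n(\E W^d)^{n/d}$. So we have to show that $\E W^d\le(1-0.8b)^d$.

We claim that $F(x)\le0.066$ for $1.69\le x\le2.5$. Write $u=b_*x$.
\begin{itemize}
\item If $d=5$, then $0.56\le u\le0.84$ and $F\le0.32^{5/2}$.
\item If $d\ge6$ and $u\ge0.45$, then $u\le0.76$ and $F\le0.404^3$.
\item If $d\ge6$ and $u\le0.45$, then $1-2u+\frac32u^2\le e^{-2u}$, so $F\le e^{-db_*x}\le e^{-3}$.
\end{itemize}
For all $u\ge0$ we have $1-2u+\frac32u^2\le e^u$, so $F(x)\le e^{1.25x}$ by (\ref{bstar}). Next, (\ref{tail}) gives
$$\Prob(M/\omega>x)\le e^{-4(\omega x-m_1)^2}\le\omega^{-1}e^{-4(x-m_1)^2},\qquad x\ge1.69.$$
Thus $\Prob(M/\omega>1.69)\le0.0755/\omega$. Integration by parts also gives $\E[e^{1.25M/\omega};M/\omega>2.5]\le0.0008/\omega$. Together with (\ref{power}) this yields
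$$\E W^d\le(1-0.828b)^d+0.006/\omega .$$

On the other hand, by convexity and $b=b_*/\omega$,
$$(1-0.8b)^d-(1-0.828b)^d\ge\frac{0.028}\omega\,db_*(1-0.828b_*)^{d-1}.$$
For $d=5,\dots,8$ the number $db_*(1-0.828b_*)^{d-1}$ exceeds $0.38$. For $d\ge9$ it is at least $2.04\,e^{-0.828\cdot2.67}>0.22$, by (\ref{bstar}) and $1-x\ge e^{-x/(1-x)}$. Since $0.028\cdot0.22>0.006$, the lemma follows.
\end{proof}

Lemmas \ref{poly} and \ref{roots} and the bounds (\ref{mom}) give, for either parity of $d$,
\begin{equation}\label{Phi}
\frac{N(k)}C\le\sum_{i=0}^d\binom di\xi_i\sigma^iK^{d-i}+D .
\end{equation}
We will show that the right side is at most $(K+\kappa\sigma)^d$, with $\kappa$ taken from the following table. The function $\Theta$ is defined below.
$$\begin{array}{c|c|c|c}
d&\kappa&z&\Theta(\kappa,z)\\\hline
5,\ 6&1.32&0.92&<-0.15\\
7,\ 8&1.38&1.10&<-0.22\\
\ge9&1.42&1.25&<-0.17
\end{array}$$
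The entries satisfy
\begin{equation}\label{kz}
\kappa\sigma\le0.79g,\qquad(d-2)\sigma/K\le z .
\end{equation}
For the first inequality, (\ref{g}) gives $g^2/\sigma^2>4d(2d+1)/((d+1)(2d+3))$. This increases with $d$, so it is enough to check $d=5,7,9$. For the second we may take $k=k_*$. When $d=5,\dots,8$ the left side is below $0.81$, $0.92$, $1.02$, $1.10$. When $d\ge9$ the inequality follows from
$$\sigma\le\frac12\sqrt{\frac d2}\Big(1+\frac5{4d}\Big),\qquad K\ge\frac25\sqrt{\frac d2}\Big(d-\frac2{3d}\Big).$$

Let $U=\binom d2\sigma^2K^{d-2}$. For $d\ge5$ we have $K\ge0.73d$, $d!!\le d^{(d-1)/2}$, $\sigma_+^2\le1.2\sigma^2$ and $\sigma_+\le0.65\cdot0.73\sqrt d$. Hence by (\ref{mom})
$$\frac DU\le\frac{2.4\,\kappa_0}{(d-1)\sqrt d}\,0.65^{d-2}<0.1 .$$

For our values of $\kappa$, the difference $\xi_i-\kappa^i$ is negative for $i=1,2,4$ and positive for all other $i\ge1$. We discard the term $i=4$. For $i=1$ we use $(d-2)/(d-1)\ge3/4$, and for $i\ge3$ we use $\binom di\le2\binom d2(d-2)^{i-2}/i!$. With (\ref{kz}) this gives
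\begin{multline*}
\frac1U\sum_{i=0}^d\binom di(\xi_i-\kappa^i)\sigma^iK^{d-i}\\
\le-\frac{3(\kappa-\kappa_0)}{2z}+1-\kappa^2+\sum_{i\ge3,\ i\ne4}\frac{2(\xi_i-\kappa^i)z^{i-2}}{i!}=:\Theta(\kappa,z).
\end{multline*}
Since $\sum_{i\ge0}\xi_iz^i/i!=(1+\kappa_0z)e^{z^2/2}$, we have the closed form
$$\Theta(\kappa,z)=\frac2{z^2}\left[(1+\kappa_0z)e^{z^2/2}-e^{\kappa z}+\frac{(\kappa-\kappa_0)z}4+\frac{(\kappa^4-3)z^4}{24}\right].$$
Evaluating it gives the last column of the table. In each row $\Theta+0.1<0$, so (\ref{Phi}) and (\ref{kz}) yield
$$N(k)/C\le(K+\kappa\sigma)^d\le(k-0.01g)^d\le k^d\exp\big(-0.007\,d^{3/2}/k\big).$$
This implies (\ref{goal}) and completes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}
\bibitem{B} F. A. Berezin; \textit{Covariant and contravariant symbols of operators}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf36} (1972), 1134--1167.
\bibitem{BS} M. van den Berg and S. Srisatkunarajah; \textit{Heat equation for a region in $\R^2$ with a polygonal boundary}, J. London Math. Soc. (2) {\bf37} (1988), 119--127.
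\bibitem{D} D. A. Darling; \textit{On the supremum of a certain Gaussian process}, Ann. Probab. {\bf11} (1983), 803--806.
\bibitem{ELM} R. Endo, X. Liu and P. Mariano; \textit{Sharp Dirichlet eigenvalue inequalities on triangles}, arXiv:2605.04331.
\bibitem{Fe} B. V. Fedosov; \textit{Asymptotic formulae for the eigenvalues of the Laplace operator for a polyhedron}, Dokl. Akad. Nauk SSSR {\bf157} (1964), 536--538.
\bibitem{FLPS} N. Filonov, M. Levitin, I. Polterovich and D. A. Sher; \textit{P\'olya's conjecture for Euclidean balls}, Invent. Math. {\bf234} (2023), 129--169.
\bibitem{FLPS2} N. Filonov, M. Levitin, I. Polterovich and D. A. Sher; \textit{P\'olya's conjecture for Dirichlet eigenvalues of annuli}, arXiv preprint, 2025.
\bibitem{FL} R. L. Frank and S. Larson; \textit{Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains}, arXiv preprint, 2024.
\bibitem{Go} A. Goldman; \textit{Le spectre de certaines mosa\"\i ques poissoniennes du plan et l'enveloppe convexe du pont brownien}, Probab. Theory Related Fields {\bf105} (1996), 57--83.
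\bibitem{HH} E. M. Harrell II and L. Hermi; \textit{Differential inequalities for Riesz means and Weyl-type bounds for eigenvalues}, J. Funct. Anal. {\bf254} (2008), 3173--3191.
\bibitem{HW} X. He and Z. Wang; \textit{P\'olya's conjecture for thin products}, arXiv preprint, 2024.
\bibitem{J} S. Janson; \textit{Brownian excursion area, Wright's constants in graph enumeration, and other Brownian areas}, Probab. Surv. {\bf4} (2007), 80--145.
\bibitem{JL} R. Jiang and F. Lin; \textit{P\'olya's conjecture up to $\epsilon$-loss and quantitative estimates for the remainder of Weyl's law}, arXiv preprint, 2025.
\bibitem{K} M. Kac; \textit{Can one hear the shape of a drum?}, Amer. Math. Monthly {\bf73} (1966), no. 4, part II, 1--23.
\bibitem{L} A. Laptev; \textit{Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces}, J. Funct. Anal. {\bf151} (1997), 531--545.
\bibitem{Le} M. Ledoux; \textit{The concentration of measure phenomenon}, Amer. Math. Soc., Providence, 2001.
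\bibitem{LY} P. Li and S.-T. Yau; \textit{On the Schr\"odinger equation and the eigenvalue problem}, Comm. Math. Phys. {\bf88} (1983), 309--318.
\bibitem{Li} Y. Li; \textit{P\'olya's conjecture for Dirichlet eigenvalues of spherical shells and Aharonov--Bohm annuli}, arXiv:2610.27707.
\bibitem{Po} G. P\'olya; \textit{On the eigenvalues of vibrating membranes}, Proc. London Math. Soc. (3) {\bf11} (1961), 419--433.
\bibitem{Pr} M. H. Protter; \textit{A lower bound for the fundamental frequency of a convex region}, Proc. Amer. Math. Soc. {\bf81} (1981), 65--70.
\bibitem{Sa} Yu. Safarov; \textit{Fourier Tauberian theorems and applications}, J. Funct. Anal. {\bf185} (2001), 111--128.
\bibitem{S} B. Siudeja; \textit{Sharp bounds for eigenvalues of triangles}, Michigan Math. J. {\bf55} (2007), 243--254.
\bibitem{TW} Q. Tang and Z. Wang; \textit{Strict Dirichlet P\'olya inequality for simply connected planar domains}, arXiv:2610.13139.
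\bibitem{T} E. C. Titchmarsh; \textit{The theory of functions}, 2nd ed., Oxford Univ. Press, 1939.
\bibitem{W1} G. N. Watson; \textit{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge Univ. Press, 1944.
\bibitem{W2} G. N. Watson; \textit{A note on Gamma functions}, Edinburgh Math. Notes {\bf42} (1959), 7--9.
\end{thebibliography}

\end{document}
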